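# Equidistribution of unipotent orbits with a polynomial rate in arithmetic quotients of any rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lin proved equidistribution with a polynomial error term for expanding horospheres of a semisimple subgroup $H$ of a perfect group $G$. He assumed that $\mathfrak g/\mathfrak h$ is irreducible and satisfies a Schubert condition. We remove both assumptions, allowing intermediate subgroups and a centralizer. We deduce this from a polynomial-rate form of Ratner's equidistribution theorem. In semisimple groups, the latter applies to every one-parameter unipotent subgroup.

## 1. Introduction

Let $\mathbf G\le \mathrm{SL}_N$ be a connected perfect $\mathbb Q$-group of dimension $d$. Put $G=\mathbf G(\mathbb R)^\circ$, $\Gamma=G\cap \mathrm{SL}_N(\mathbb Z)$ and $X=G/\Gamma$, with invariant probability measure $\mu$. Fix a right-invariant Riemannian metric on $G$, and let $\|\phi\|_{\rm Lip}$ be the sup norm plus the Lipschitz constant. Write $|g|=\max(\|g\|,\|g^{-1}\|)$ and $|x|=\min\{|g|:x=g\Gamma\}$.

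Let $\mathcal H$ be the set of connected $\mathbb Q$-subgroups $1\ne\mathbf M\ne\mathbf G$ whose radical is unipotent. Let $v_M\in\bigwedge^{\dim\mathbf M}\mathfrak g$ be a primitive integral vector representing $\operatorname{Lie}\mathbf M$, and put $\operatorname{ht}\mathbf M=\|v_M\|$.

Let $H\le G$ be a nontrivial connected semisimple subgroup without compact factors. Let $\mathbf a\in\mathfrak h$ be $\mathbb R$-diagonalizable, with nonzero projection to every simple factor. Put $a_t=\exp(t\mathbf a)$, and let $U\le H$ be the expanding horospherical subgroup. Let $\mathcal B$ be the exponential of the unit ball of $\mathfrak u$, with normalized Haar measure $du$.

### Previous results

The qualitative theory is due to Ratner [Ra] and, for expanding translates, Shah [Sh]. Beyond horospherical groups and nilmanifolds, the main polynomial-rate results for unipotent orbits known to me are these.

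* Affine quotients: Strömbergsson [St], Kim [Ki], Strömbergsson–Södergren–Vishe [SSV].
* Groups of absolute rank two: Lindenstrauss–Mohammadi–Wang [LMW], Yang [Ya], Lindenstrauss–Mohammadi–Wang–Yang [LMWY]. Xing [Xi] treats polynomial trajectories in $\mathrm{SL}_3$.
* Forms of $\mathrm{SL}_2^n$, where intermediate subgroups occur: Lindenstrauss–Mohammadi–Yang [LMY].
* Arbitrary rank: Lin [Lin, Theorem 1.1]. He assumes that an $H$-invariant complement of $\mathfrak h$ is irreducible, and that the $H$-orbit of its $U$-fixed subspace lies in no proper Schubert variety.

### New results

**Theorem 1.** There are $A_1>A_2\ge1$ and $\kappa>0$, depending only on the data above, with the following property. For $x_0=g_0\Gamma$, $R\ge(2|g_0|)^{A_1}$ and $T\ge R^{A_1}$, at least one of the following holds.

1. For every bounded Lipschitz $\phi$,
$$\Big|\int_{\mathcal B}\phi(a_{\log T}ux_0)\,du-\mu(\phi)\Big|\le R^{-\kappa}\|\phi\|_{\rm Lip}.$$
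2. There are $\mathbf M\in\mathcal H$ with $\operatorname{ht}\mathbf M\le R$, and $g\in G$ with $d(g,g_0)\le T^{-1/A_2}$, such that $H\subset g\mathbf M(\mathbb R)g^{-1}$.

If $\mathfrak h$ is a maximal subalgebra, (2) may be replaced by: there is $x$ with $Hx$ periodic, $\operatorname{vol}(Hx)\le R$ and $d(x,x_0)\le T^{-1/A_2}$.

Irreducibility implies maximality, so this contains Lin's dichotomy. It also covers, for example, the principal $\mathrm{SL}_2$ in every $\mathrm{SL}_n$, and $\mathrm{SO}(k,1)<\mathrm{SO}(n,1)$ for all $2\le k<n$.

**Theorem 2.** Let $\mathbf n\in\mathfrak g$ be a nonzero nilpotent element of an $\mathfrak{sl}_2$-triple, and put $u_s=\exp(s\mathbf n)$. (If $\mathbf G$ is semisimple, every nonzero nilpotent element qualifies.) There are $A\ge1$ and $\kappa>0$ such that for all $g\in G$ and $T\ge R\ge(2|g|)^A$, at least one of the following holds.

1. For every bounded Lipschitz $\phi$,
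$$\Big|\frac1T\int_0^T\phi(u_sg\Gamma)\,ds-\mu(\phi)\Big|\le R^{-\kappa}\|\phi\|_{\rm Lip}.$$
2. There is $\mathbf M\in\mathcal H$ with $\|u_sgv_M\|\le R$ and $\|\mathbf n\wedge u_sgv_M\|\le RT^{-1/A}$ for all $s\in[0,T]$.

**Corollary 3.** In Theorem 2, suppose that $\mathbf n$ and $g$ have algebraic entries and that the orbit of $g\Gamma$ is dense. Then the error in (1) is $O(T^{-c}\|\phi\|_{\rm Lip})$ for some $c>0$.

Indeed, density gives $\mathbf n\wedge gv_M\neq0$ for all $\mathbf M\in\mathcal H$. Liouville's inequality then gives $\|\mathbf n\wedge gv_M\|\gg(\operatorname{ht}\mathbf M)^{-O(1)}$, which excludes (2) for $R=T^\varepsilon$ with $\varepsilon$ small and $T$ large.

One limitation should be stated. Our exponents come from a compactness argument. They are independent of the point, the times and the test function, but the proof does not compute them.

### Method and credit

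From a counterexample we extract orbit segments whose covering numbers are *minimal at all scales*. Minimality replaces ergodicity: every long subsegment visits a substantial part of the same set. Polynomial divergence then makes this set almost invariant under larger and larger groups, until the spectral gap gives a contradiction. No discretized projection or sum-product theorem is used.

Minimal sets and polynomial divergence come from Margulis, Dani–Margulis [DM] and Ratner. Enlarging a group of almost-invariance is the scheme of [EMV, Wi] for periodic orbits. The use of entropy to reach the opposite unipotent follows Ratner and Margulis–Tomanov [MT]. Section 3 is an elementary variant of the subcritical estimates of Bénard–He [BH] and Lin. The combination of a closing lemma with a spectral gap follows [LMW, Lin].

## 2. Tools

In §§2–7 we prove Theorem 2. There, $H$ denotes the image of $\mathrm{SL}_2(\mathbb R)$ attached to the triple. The elements $u_s$, $u_s^-$ are the upper and lower unipotents, and $a_t=\exp(t\mathbf a)=\operatorname{diag}(e^t,e^{-t})$.

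If $\mathbf n$ is tangent to a proper normal $\mathbb Q$-subgroup, then (2) holds for large $A$. So assume it is not. Since $\mathbf G$ is perfect, each proper connected normal $\mathbb Q$-subgroup $\mathbf M$ lies in one of finitely many maximal ones. Hence $\|\mathbf n\wedge v_M\|\gg1$. This excludes the normal-subgroup alternatives in the two results (A) and (C) below.

Fix a sufficiently large constant $A_0$. An *$R$-obstruction* for $(x,T)$, where $x=g\Gamma$, is a group $\mathbf M\in\mathcal H$ with
$$\|u_sgv_M\|\le R,\qquad \|\mathbf n\wedge u_sgv_M\|\le RT^{-1/A_0}\qquad(0\le s\le T).$$
We call $(x,T)$ *$R$-free* if $T\ge R$ and there is no $R$-obstruction. Let $B(\rho)$ be the open $\rho$-ball about $1\in G$.

**(A) Avoidance.** *Let $0<\eta<1/A_0$, $S\ge\max(|x|,1/\eta)$ and $T\ge3$. Suppose $(x,T)$ has no $S^{A_0}$-obstruction. Then all $s\in[0,T]$ outside a proportion $A_0\eta^{1/A_0}$ satisfy $|u_sx|\le1/\eta$ and*
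$$\|\mathbf n\wedge u_sgv_M\|\ge S^{-A_0}\quad\text{whenever }\mathbf M\in\mathcal H,\ \|u_sgv_M\|\le S.$$

This is [LMMS, Theorem 1.4], combined with [LMMS, Lemma 2.8]. That lemma bounds $|g\Gamma|$ polynomially in the inverse length of the shortest vector of $\operatorname{Ad}(g)\mathfrak g(\mathbb Z)$.

By [LMMS, Theorem 3.2], (A) also holds for the group $U$ of Theorem 1, if $U$ lies in no proper normal $\mathbb Q$-subgroup. One replaces $u_{[0,T]}$ by $a_{\log T}\mathcal B'a_{-\log T}$, for a fixed bounded neighbourhood $\mathcal B'$ of $1$ in $U$. One replaces $\|\mathbf n\wedge\cdot\|$ by the maximum of $\|\mathbf z\wedge\cdot\|$ over unit $\mathbf z\in\mathfrak u$.

**(C) Closing lemma.** *Let $\mathfrak m$ be any proper subalgebra, with unit ball $\mathfrak m_1$. Let $T>S\ge(2|x|)^{A_0}$, and suppose $(x,T)$ has no $S^{A_0}$-obstruction. If $J\subset[0,T]$ satisfies*
$$u_sx\in B(S^{-2})\exp(\mathfrak m_1)u_{s'}x\qquad(s,s'\in J),$$
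*then $|J|\le S^{-1/A_0}T$.*

Theorem 1.1 of [LMMSW] gives this conclusion, uniformly in $\mathfrak m$, when the displacements are bounded and move $\mathfrak m$ by at most $1/S$. It assumes that $\mathfrak m+\operatorname{rad}\mathfrak g$ is not a proper ideal. Every maximal subalgebra of a perfect algebra has this property, and we may enlarge $\mathfrak m$ to a maximal subalgebra.

**(M) Mean ergodic theorem.** *There is $\kappa_0>0$ such that*
$$\Big\|\frac1\tau\int_0^\tau\phi\circ u_s\,ds-\mu(\phi)\Big\|_{L^2}\ll\tau^{-\kappa_0}\|\phi\|_{\rm Lip}\qquad(\tau\ge1).$$

This follows from the spectral gap; see the Appendix.

We also use **Łojasiewicz's inequality** [BCR, §2.6]. If $f_1,f_2$ are continuous semialgebraic functions on a compact semialgebraic set, and $f_2$ vanishes wherever $f_1$ does, then $|f_2|^C\ll|f_1|$ for some $C$.

**Volumes and cells.** Put $|Y|_\rho=\mu(B(\rho)Y)$. Covering balls by left translates gives $|gY|_{C\rho}\ll_C|Y|_\rho$ for bounded $g$.

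The *$\rho$-cells* are the Voronoi cells of a fixed maximal $\rho$-separated subset of $X$. A ball of radius $O(\rho)$ meets $O(1)$ cells. The injectivity radius at $y$ is $\gg|y|^{-O(1)}$. Hence, if $|y|\le\rho^{-o(1)}$ on $Y$, then $Y$ meets $\asymp\rho^{-d}|Y|_\rho$ cells.

For a finite measure $m$ on $G$, invariance of $\mu$ gives:
$$m\{g:gz\in Y\}\ge\beta\ \text{ for all }z\in Z\quad\Longrightarrow\quad\mu(Z)\le m(G)\mu(Y)/\beta.\tag{2.1}$$

**Lemma 2.1 (rising sun).** Let $f:[0,T]\to[-1,1]$ have integral at least $\theta T>0$. Then there is a set of $s$ of measure at least $\theta T/6$ for which $\int_s^{s+\tau}f\ge\theta\tau/2$ for all $0\le\tau\le\theta T/6$.

*Proof.* The function $\Phi(s)=\int_0^s(f-\theta/2)$ is $3/2$-Lipschitz. The image under $\Phi$ of $\{s:\Phi(s)=\min_{[s,T]}\Phi\}$ contains $[0,\theta T/2]$. So this set has measure at least $\theta T/3$. Discard the last $\theta T/6$ of the interval. ∎

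## 3. Entropy does not decrease

We write $\mathsf H$ for Shannon entropy. Fix $\rho>0$ and $\ell\ge1$, and put $\rho_j=\rho e^{-j\ell}$. For a bounded random vector $Z\in\mathfrak g$, let $[Z]_j$ be the cube of side $\rho_j$ containing it, in a basis of $\mathbf a$-eigenvectors. Put $h_j(Z)=\mathsf H([Z]_j)$.

**Lemma 3.1.** For distinct $\sigma_1,\sigma_2\in[-1,1]$ and $q\ge1$, put $\Delta=\log(4/|\sigma_1-\sigma_2|)$. Then
$$\sum_{j=1}^q\sum_{i=1}^2h_j(\operatorname{Ad}(a_\ell u_{\sigma_i})Z)\ge2\sum_{j=1}^qh_j(Z)-O(\ell+q\Delta).$$

*Proof.* The weights of $\mathbf a$ are integers in some interval $[-k,k]$. Let $\pi_m$ be the projection to the weights $\ge m$. Put
$$Z_i=\operatorname{Ad}(u_{\sigma_i})Z,\qquad p_{i,m}(j)=\mathsf H\big([\pi_mZ_i]_j\mid[Z]_{j-1}\big)=O(\ell).$$

Up to boundedly many choices, $[\operatorname{Ad}(a_\ell)Z_i]_j$ determines all the variables $[\pi_mZ_i]_{j+m}$, $-k\le m\le k$. In the same sense, $[Z]_{j+m-1}$ determines those with index less than $m$. The chain rule gives
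$$h_j(\operatorname{Ad}(a_\ell)Z_i)\ge h_{j-k}(Z)+\sum_{m=1-k}^kp_{i,m}(j+m)-O(1).\tag{3.1}$$

The map $Z\mapsto(\pi_mZ_1,\pi_{1-m}Z_2)$ is injective. Indeed, view an irreducible summand as the binary forms of degree $n$. A form in the kernel vanishes at two distinct points, to orders at least $(n-m+1)/2$ and $(n+m)/2$, so it is zero.

The weights are symmetric, so the map is bijective. As a map of $Z_1$, its determinant is a polynomial in $\sigma_1-\sigma_2$ with no nonzero real root. Its inverse therefore has norm $e^{O(\Delta)}$, and
$$p_{1,m}(j)+p_{2,1-m}(j)\ge h_j(Z)-h_{j-1}(Z)-O(\Delta).$$

Sum (3.1) over $i$ and $j$. Shifting the index $j+m$ to $j$ costs $O(\ell)$. Thus the terms $p_{i,m}$ contribute at least $2k(h_q(Z)-h_0(Z))-O(\ell+q\Delta)$. Finally,
$$2\sum_j(h_j(Z)-h_{j-k}(Z))=2k(h_q(Z)-h_0(Z))+O(\ell).\qquad∎$$

A random point $z\in X$ is *$K$-spread* if its law is at most $e^K\int_0^1(u_s)_*\lambda\,ds$ for some probability measure $\lambda$ on $X$. Let $\mathsf H_\rho(z)$ be the entropy of its $\rho$-cell.

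**Lemma 3.2.** Let $\rho\to0$, $t\asymp\log(1/\rho)$ and $1\le K=o(\log(1/\rho))$. Suppose that, uniformly for $0\le t'\le t$, the point $a_{t'}z$ is $K$-spread and $|a_{t'}z|\le\rho^{-o(1)}$. Then
$$\mathsf H_\rho(z)\le \mathsf H_\rho(a_tz)+o(\log(1/\rho)).$$

*Proof.* Choose $\ell\asymp(Kt)^{1/2}$ with $t/\ell$ an integer, and $q=\lceil(t/K)^{1/4}\rceil$. Then $q\ell=o(t)$. We first compare $z$ with $a_\ell z$.

Write $z=u_s\xi$, where $(s,\xi)$ has density at most $e^K$ with respect to $ds\,d\lambda$. Let $\Psi$ be the density of $\xi$. Given $\xi$, the density of $s$ is at most $D(\xi)=e^K/\Psi(\xi)$. Since $\int\Psi\log\Psi\,d\lambda\ge0$, we have $\mathbb E\log D\le K$.

Take $s_0,s_1,s_2$ to be conditionally independent copies of $s$ given $\xi$. Put $z_i=u_{s_i}\xi$, $\sigma_i=s_i-s_0$ and $\sigma=(\sigma_1,\sigma_2)$. Each $z_i$ has the law of $z$. The density bound controls the mutual information and the separation:
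$$I(z_0;\sigma)\le2K+O(1),\qquad\mathbb E\log(4/|\sigma_1-\sigma_2|)\le K+O(1).$$

Let $Q$ be the $\rho^{1/2}$-cell of $z_0$, with centre $x_Q$. Write $z_0=\exp(Z)x_Q$ with $\|Z\|\ll\rho^{1/2}$. Then
$$a_\ell z_i=\exp(\operatorname{Ad}(a_\ell u_{\sigma_i})Z)\,a_\ell u_{\sigma_i}x_Q.$$
The vector in the exponential is much shorter than the injectivity radius, so these charts are uniformly bi-Lipschitz. Moreover, $\sigma$ and the $\rho_j$-cell of $a_\ell z_i$ determine $Q$ up to $O(1)$ choices. Hence, for $1\le j\le q$,
$$\mathsf H_{\rho_j}(a_\ell z)\ge\mathsf H(Q\mid\sigma)+\mathsf H\big([\operatorname{Ad}(a_\ell u_{\sigma_i})Z]_j\mid Q,\sigma\big)-O(1),$$
$$\mathsf H_{\rho_j}(z)\le\mathsf H(Q\mid\sigma)+\mathsf H\big([Z]_j\mid Q,\sigma\big)+O(K).$$

Apply Lemma 3.1 conditionally on $(Q,\sigma)$. It shows that $q^{-1}\sum_j\mathsf H_{\rho_j}$ decreases by at most $O(\ell/q+K)$ under $a_\ell$. Iterate this $t/\ell$ times. The average differs from $\mathsf H_\rho$ by $O(q\ell)$, so the total loss is $O(t/q+tK/\ell+q\ell)=o(t)$. ∎

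## 4. A minimal counterexample

Given $x$, write $x_s=u_sx$ and $F(J)=\{x_s:s\in J\}$. Sets of times are Borel. A *sample of level $j$* is a tuple $(\delta,x,T,E)$, with $0<\delta\le1/(j+1)$, such that:

* $(x,T)$ is $\delta^{-j}$-free;
* $E\subset[0,T]$ and $|E|\ge\delta^{1/j}T$;
* $|y|\le\delta^{-1/j}$ for $y=x$ and for all $y\in F:=F(E)$.

A sequence of samples, indexed by $n$, is *admissible* if its levels tend to infinity. We suppress $n$ from the notation. Let $B_H$ be the unit ball of $H$. Put $B_A=a_{[0,1]}$ and $B_P=a_{[0,1]}u^-_{[0,1]}$.

**Lemma 4.1.** Fix an admissible sequence and $r_0,r_1\in\mathbb N$. Put $t=r_0\log(1/\delta)$. There is an admissible sequence with the same $\delta$ whose point sets $F'$ satisfy, for $\rho=\delta^r$ and $r=1,\dots,r_1$,
$$|F'|_\rho\le\delta^{-o(1)}|F|_\rho,\qquad|B_HF'|_\rho\le\delta^{-o(1)}|a_tB_Pa_{-t}F|_\rho.$$

*Proof.* We shrink $E$ a bounded number of times, keeping $|E|\ge\delta^{o(1)}T$, and take $F'=a_{-t}F(E)$.

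For $0\le t'\le t$, an $R$-obstruction for $(a_{-t'}x,e^{-2t'}T)$ is a $\delta^{-O(1)}R$-obstruction for $(x,T)$. So (A) applies at each integer $t'\le t$, with $\eta=\delta^{o(1)}$ chosen so that $t\eta^{1/A_0}=o(|E|/T)$. After discarding at most half of $E$, we have $|a_{-t'}x_s|\le\delta^{-o(1)}$ for all $s\in E$ and $0\le t'\le t$.

We use the following consequence of Markov's inequality. If $\mathsf H_\rho(z)\le h$, then $z$ lies in some union of at most $e^{h+1}$ cells with probability at least $1/(h+1)$.

*First inequality.* Take $s$ uniform in $E$ and $z=a_{-t}x_s$. The law of each $a_{t'}z$ is at most $T/|E|$ times the uniform measure on an orbit segment of length at least 1. So $a_{t'}z$ is $K$-spread with $K=o(\log(1/\delta))$. By Lemma 3.2 and Markov's inequality, $z$ lies with probability $\delta^{o(1)}$ in a union of $\delta^{-o(1)}\rho^{-d}|F|_\rho$ cells. Shrink $E$ accordingly.

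*Second inequality.* Take $z=a_\alpha u^-_\lambda a_{-t}x_s$, with $\alpha,\lambda\in[0,1]$ and $s\in E$ independent and uniform. For $\varepsilon=e^{-2t'}$, $\sigma\in[0,1]$ and $D=1+\varepsilon\lambda\sigma$, we have
$$a_\alpha u^-_{\varepsilon\lambda}u_\sigma=u_{e^{2\alpha}\sigma/D}\,a_{\alpha-\log D}\,u^-_{\varepsilon\lambda/D}.$$
The map $(\sigma,\alpha,\lambda)\mapsto(e^{2\alpha}\sigma/D,\alpha-\log D,\lambda/D)$ is injective and bounded, with Jacobian $\asymp1$ uniformly in $\varepsilon$. Hence each $a_{t'}z$ is again $o(\log(1/\delta))$-spread. We obtain a union $Y$ of cells with
$$|Y|_\rho\le\delta^{-o(1)}|a_tB_Pa_{-t}F|_\rho,\qquad\beta:=\mathbb P(z\in Y)\ge\delta^{o(1)}.$$

Tile $[0,T]$ by intervals $I$ of length $e^{2t}$, and put $\xi_I=a_{-t}x_{\min I}$. For a fixed large compact $\Omega\subset H$, let $f_I$ be the Haar measure of $\{h\in\Omega:h\xi_I\in Y\}$. Then $\mathbb P(z\in Y,\ s\in I)\ll f_I|I|/|E|$. So, for a small constant $c$, the intervals with $f_I\ge c\beta|E|/T$ contain a proportion at least $\beta/2$ of $E$. Keep only these intervals.

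Now every point of $B(\rho)B_Ha_{-t}F(E)$ is sent into $B(O(\rho))Y$ by a bounded subset of $H$ of measure $\delta^{o(1)}$. The second inequality follows from (2.1).

Do this for $r=1,\dots,r_1$. Finally, move the base point to $a_{-t}x_{s_0}$, where $s_0\in E$ has at least half of $E$ to its right. Keep that part of $E$, and use the length $e^{-2t}T$. By polynomial extrapolation, moving the base point changes the freeness parameter by a bounded factor. ∎

**Proposition 4.2.** Suppose Theorem 2 is false. Then there are an admissible sequence, $\gamma>0$ and constants $C(r)$ such that, for each $r\in\mathbb N$, all large $n$, and $\rho=\delta^r$:

* **(P1)** $|F|_\rho\le\rho^\gamma$.
* **(P2)** $|F(J)|_\rho\ge\delta\dfrac{|J|}{|I|}|F|_\rho$ for all intervals $I$ with $|I|\ge\delta^{-C(r)}$ and all $J\subset E\cap I$.
* **(P3)** $|B_AF(J)|_\rho\ge\delta\dfrac{|J|}{T}|B_HF|_\rho$ for all $J\subset E$.

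*Proof.* The *profile* of an admissible sequence is the pair of functions
$$\mathsf v(r)=\lim_n\frac{\log|F|_{\delta^r}}{\log\delta},\qquad\mathsf w(r)=\lim_n\frac{\log|B_HF|_{\delta^r}}{\log\delta}\qquad(r\in\mathbb N).$$
These limits exist along a subsequence and lie in $[0,dr]$. Smaller sets have larger profiles. By a diagonal argument, the set $\mathcal K$ of all profiles is compact for pointwise convergence.

**Step 1: a profile with $\mathsf v(r)\ge2\gamma r$.** The theorem fails for $A=n$ and $\kappa=1/n$. So there are $R\ge(2|x|)^n$, an $R$-free pair $(x,T)$, and a real $\phi$ with $\mu(\phi)=0$ and $\|\phi\|_{\rm Lip}\le1$, whose orbit average is at least $\theta=R^{-1/n}/4$. Put $\delta=R^{-1/\sqrt n}$, so that $\theta=\delta^{o(1)}$.

Let $E$ be given by Lemma 2.1 for $f(s)=\phi(x_s)$. Discarding cusp excursions by (A) gives an admissible sequence.

Choose $c>0$ so that, for $s\le\tau=\delta^{-cr}$, the map $u_s$ is $\delta^{-r/2}$-Lipschitz. Then $\tau^{-1}\int_0^\tau\phi\circ u_s\,ds\ge\theta/4$ on $B(\delta^r)F$. By (M), $|F|_{\delta^r}\ll\theta^{-2}\tau^{-2\kappa_0}$. Take $\gamma=c\kappa_0$.

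**Step 2: the minimal sequence.** Among the profiles with $\mathsf v(r)\ge2\gamma r$ for all $r$, maximize $\sum_r2^{-r}(\mathsf v(r)+\mathsf w(r))$. Fix a sequence with the maximizing profile. It satisfies (P1), and
$$\text{no other element of $\mathcal K$ dominates $(\mathsf v,\mathsf w)$ coordinatewise.}\tag{4.1}$$

For each fixed $r$ we will obtain (P2) and (P3) by deleting a set of measure $o(|E|)$. Deleting these sets for $r\le r_n$, with $r_n\to\infty$ slowly, then finishes the proof.

The deletions use the following observation. Let $\psi$ be a countably subadditive set function on a bounded set of times, and let $\lambda>0$. Let $J^*$ be the union of a maximal disjoint family of sets $J$ with $\psi(J)<\lambda|J|$. This family is countable. So $\psi(J^*)\le\lambda|J^*|$, while $\psi(J)\ge\lambda|J|$ for every $J$ disjoint from $J^*$.

**Step 3: (P2).** There is $j=j(r)$ such that, for $n\ge j$, every level-$j$ sample with the same $\delta$ and with point set $F'\subset F$ has
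$$|F'|_\rho\ge\delta^{\mathsf v(r)+1/2}.\tag{4.2}$$
Otherwise counterexamples with $j\to\infty$ would form an admissible sequence contradicting (4.1).

Apply (A) with $\eta=\delta^{1/j}$ and $S=\delta^{-j}$. Put $W=S^{A_0(A_0+2)}=:\delta^{-C(r)}$. Outside a proportion $O(\delta^{1/(jA_0)})$ of the times $s$, we have $|x_s|\le\delta^{-1/j}$ and $(x_s,W)$ is $\delta^{-j}$-free.

Tile $[0,T]$ by intervals of length $W$. For a suitable offset, the tiles not starting at such a time have total length $o(|E|)$. Delete them.

In each remaining tile, delete the set $J^*\subset E$ for $\psi(J)=|F(J)|_\rho$ and $\lambda=\delta^{\mathsf v(r)+2/3}/W$. By (4.2), $|J^*|<\delta^{1/j}W$. So the total deleted measure is $o(|E|)$.

An interval $I$ with $|I|\ge W$ meets at most $3|I|/W$ tiles. Hence any remaining $J\subset I$ satisfies $|F(J)|_\rho\ge\delta^{\mathsf v(r)+2/3}|J|/(3|I|)$. This gives (P2).

**Step 4: (P3).** Take the set $J^*\subset E$ for $\psi(J)=|B_AF(J)|_\rho$ and $\lambda=\delta^{\mathsf w(r)+1/2}/T$. It suffices to show $|J^*|=o(|E|)$.

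If not, $(\delta,x,T,J^*)$ is admissible along a subsequence. Apply Lemma 4.1 to it with $r_0=r$ and $r_1\ge r$. The set $a_tB_Pa_{-t}$ lies both in $B_P$ and in $B(\delta^r)B_A$. We therefore get a profile $(\mathsf v',\mathsf w')$ that dominates $(\mathsf v,\mathsf w)$ on $\{1,\dots,r_1\}$ and has $\mathsf w'(r)\ge\mathsf w(r)+1/2$. Let $r_1\to\infty$. Compactness of $\mathcal K$ gives a contradiction to (4.1). ∎

## 5. Almost invariance

Fix the sequence of Proposition 4.2. We will derive a contradiction. All objects may depend on $n$, but implied constants may not. Statements are meant for large $n$.

Write $a\gtrsim b$ if $a\ge\delta^{O(1)}b$. A quantity is

* *substantial* if it is $\gtrsim1$;
* *negligible* if it is eventually at most $\delta^C$, for every $C$;
* *huge* if its inverse is negligible.

A set $J\subset E$ is substantial if $|J|\gtrsim T$. Other sets are substantial if their measure is. For families of quantities, these bounds are understood to be uniform.

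By (P1), $|F|_\rho$ is negligible whenever $\rho$ is. Given a huge $W\le T$, put $\rho=\delta^{r_n}$ with $r_n\to\infty$ slowly enough. Then $\rho$ is negligible, $\rho\ge1/W$, (P3) holds, and (P2) holds for all $|I|\ge W$. We call such a $\rho$ *adapted to $W$*.

**Definition.** Let $m$ be a probability measure supported in a fixed compact subset of $G$. A substantial set $E'\subset E$ is *$m$-stable* if there is a negligible $\rho_0$, its *precision*, with the following property. Every substantial $J\subset E'$ contains some $s$ with
$$m\{g:gx_s\in B(\rho_0)F(J)\}\gtrsim1.\tag{5.1}$$

Stability passes to substantial subsets and to subsequences. It has two further properties.

* (5.1) then holds uniformly on at least half of $J$. To see this, apply the definition to the part of $J$ where the left side is at most its median.
* Stability for $m_1$ and $m_2$ implies stability for $m_1*m_2$. To see this, apply $m_2$-stability to the half of $J$ on which (5.1) holds for $m_1$.

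Let $\check m$ be the image of $m$ under inversion.

**Lemma 5.1.** Let $\rho$ be adapted, let $|Y|_\rho\lesssim|F|_\rho$, and let $E'$ be substantial. If
$$m\{g:gx_s\in B(O(\rho))Y\}\gtrsim1\qquad(s\in E'),$$
then $E'$ is $\check m*m$-stable.

*Proof.* Let $J\subset E'$ be substantial and put $Z=B(\rho)F(J)$. By (P2) with $I=[0,T]$, we have $\mu(Z)\gtrsim|F|_\rho$.

The function $f=\int1_{gZ}\,dm(g)$ has integral $\gtrsim\mu(Z)$ over $B(O(\rho))Y$, a set of measure $\lesssim\mu(Z)$. By Cauchy–Schwarz,
$$\int_Z(\check m*m)\{g:gz\in Z\}\,d\mu(z)=\|f\|_2^2\gtrsim\mu(Z).$$
Choose $z\in Z$ where the integrand is substantial, and $s\in J$ with $z\in B(\rho)x_s$. This gives (5.1) with precision $O(\rho)$. ∎

Let $E'$ be substantial, let $\rho$ be adapted to $W$, and let $N_\rho$ be the number of $\rho$-cells meeting $F$. We define two substantial subsets $E^\natural\subset E^\flat\subset E'$.

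* $E^\flat$ consists of the $s\in E'$ for which the cell of $x_s$ is visited, during $E'$, for total time at least $|E'|/(2N_\rho)$. Thus $|E^\flat|\ge|E'|/2$.
* $E^\natural$ is given by Lemma 2.1 for $f=1_{E^\flat}$. By Lebesgue's density theorem we may take it inside $E^\flat$. It satisfies
$$|E^\flat\cap[s,s+\tau]|\gtrsim\tau\qquad(s\in E^\natural,\ 0<\tau\le\sqrt T).\tag{5.2}$$

The next lemma turns the divergence of one pair of orbits into almost invariance of the whole set.

**Lemma 5.2 (drift).** Let $\tau\ge W^3$. Let $f:[0,1]\to\mathbb R$ satisfy $f'\asymp\tau$, and let $c:[0,1]\to G$ be bounded and $O(1)$-Lipschitz. Suppose that, for all $\sigma$ in a substantial set $\Sigma$,
$$f(\sigma)\in E^\flat,\qquad c(\sigma)x_{f(\sigma)}\in B(O(\rho))F.$$
Then there is a substantial $E''\subset E'$ such that
$$|\{\sigma:c(\sigma)x_s\in B(O(\rho))F\}|\gtrsim1\qquad(s\in E'').$$

*Proof.* Cut $[0,1]$ into intervals $\Delta$ of length $\asymp\rho$. A substantial proportion of them satisfy $|\Sigma\cap\Delta|\gtrsim|\Delta|$. For such a $\Delta$, the interval $f(\Delta)$ has length at least $W$.

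By (P2), $F(f(\Sigma\cap\Delta))$ meets $\gtrsim N_\rho$ cells. By the definition of $E^\flat$, these cells are visited during $E'$ for time $\gtrsim T$. For every $y$ in these cells and every $\sigma\in\Delta$, we have $c(\sigma)y\in B(O(\rho))F$. Fubini's theorem finishes the proof. ∎

**Lemma 5.3.** $E$ is $\check m*m$-stable for every fixed compactly supported probability measure $m$ on $H$.

*Proof.* By Lemma 5.1, it suffices to show $|B_HF|_\rho\lesssim|F|_\rho$ for some adapted $\rho$.

Let $\rho_0$ be adapted to $T$. Choose a huge $W$ with $W^C\rho_0\to0$ for every $C$. Let $\rho$ be adapted to $W$, put $\tau=W^3$, and form $E^\flat,E^\natural$ from $E'=E$.

Put $Z=B(\rho_0)B_AF(E^\natural)$. By (P3), $\mu(Z)\gtrsim\mu(u^-_{[-1,0]}Z)$. So, by Fubini, there is $z$ for which
$$\Lambda=\{\lambda\in[0,\tfrac12]:u^-_{\lambda/\tau}z\in Z\}$$
is substantial. For $\lambda\in\Lambda$ write $u^-_{\lambda/\tau}z\in B(\rho_0)a_{\alpha_\lambda}x_{s_\lambda}$, with $\alpha_\lambda\in[0,1]$ and $s_\lambda\in E^\natural$.

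For $\sigma\in[0,1]$ and $D=(1-\sigma\lambda)^{-1}$ we have
$$u_{D\sigma\tau}\,u^-_{\lambda/\tau}=u^-_{\lambda/(D\tau)}\,a_{\log D}\,u_{\sigma\tau}.$$
Put $f_\lambda(\sigma)=s_\lambda+e^{-2\alpha_\lambda}\sigma\tau/(1-\sigma\lambda)$. Since $\rho_0\tau^{O(1)}+1/\tau\ll\rho$, the identity gives
$$x_{f_\lambda(\sigma)}\in B(O(\rho))\,a_{-\alpha_\lambda-\log(1-\sigma\lambda)}\,u_{\sigma\tau}z.$$

By (5.2), the sets $f_\lambda^{-1}(E^\flat)$ have measure at least some substantial $\beta$. Choose $\lceil2/\beta\rceil$ points of $\Lambda$ at substantial mutual distances. By Cauchy–Schwarz, for two of them, $\lambda$ and $\lambda'$, these sets intersect in measure at least $\beta^2/2$.

Lemma 5.2 now applies with $f=f_\lambda$ and $c(\sigma)=a_{\chi(\sigma)}$, where
$$\chi(\sigma)=\alpha_\lambda-\alpha_{\lambda'}+\log\frac{1-\sigma\lambda}{1-\sigma\lambda'},\qquad|\chi'|\ge|\lambda-\lambda'|\gtrsim1.$$
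So for $s$ in a substantial set $E''$, the set $\{\alpha\in[-2,2]:a_\alpha x_s\in B(O(\rho))F\}$ is substantial. By (2.1), $|B_AF(E'')|_\rho\lesssim|F|_\rho$. Then (P3) gives $|B_HF|_\rho\lesssim|F|_\rho$. ∎

## 6. Groups generated by curves

Use an inner product on $\mathfrak g$ for which $\operatorname{ad}\mathfrak h$ is closed under transposition. Let $\mathfrak g^+$ be the sum of the positive weight spaces of $\mathbf a$.

A *curve* is a map $\gamma(\sigma)=\exp P(\sigma)$, where $P$ is a $\mathfrak g^+$-valued polynomial with $P(0)=0$, of degree $O(1)$ and with coefficients $O(1)$. A *system* is a tuple $\boldsymbol\gamma=(\gamma_0,\dots,\gamma_q)$ with $q$ fixed, where $\gamma_0(\sigma)=u^-_\sigma$, $\gamma_1(\sigma)=u_\sigma$, and $\gamma_2,\dots,\gamma_q$ are curves. Systems are parametrized by the coefficients of $\gamma_2,\dots,\gamma_q$, which range over a fixed compact box centred at $0$.

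Let $\Phi$ be the product of $d$ copies of $\prod_i\gamma_i(\sigma_i')^{-1}\gamma_i(\sigma_i)$, in independent variables. It is a polynomial map on a unit cube, with $\Phi(0)=1$.

The Zariski closures of the successive products are irreducible and increasing, so they stabilize within $d$ steps. Hence the image of $\Phi$ is Zariski dense in the connected algebraic group generated by the $\gamma_i$. Let $L\supset H$ be the identity component of its real points. The values of the curves are unipotent, so $\mathfrak l$ is generated by $\mathfrak h$ and $\mathfrak l\cap\mathfrak g^+$ [Bo, §§2.2, 7.6]. In particular, $L$ fixes a unit vector $p\in\bigwedge^{\dim\mathfrak l}\mathfrak l$.

Let $B_L$ be the exponential of a ball in $\mathfrak l$ of small fixed radius, and let $m_L$ be normalized Haar measure on $B_L$. Put
$$\mathcal J_k(\boldsymbol\gamma)=\int\Big\|\bigwedge\nolimits^k(d\Phi\cdot\Phi^{-1})\Big\|_{\rm HS}^2 .$$
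This is a polynomial in the coefficients, and it is nonzero exactly when $\dim\mathfrak l\ge k$.

The system is *regular* if $\mathcal J_{\dim\mathfrak l}$ is substantial. A set $E'$ is *$\boldsymbol\gamma$-stable* if it is $\check m_i*m_i$-stable for each $i$, where $m_i=(\gamma_i)_*\mathrm{Leb}_{[0,1]}$. This property survives negligible perturbations of the coefficients.

**Lemma 6.1.**

(a) Along a subsequence, every system has a regular negligible perturbation.

Now let $\boldsymbol\gamma$ be regular and $k=\dim\mathfrak l$.

(b) Let $\gamma$ be a curve with $\sup_{\sigma\in[0,1]}\|\mathbf a\wedge\gamma(\sigma)p\|\gtrsim1$. Then any regular negligible perturbation of $(\boldsymbol\gamma,\gamma)$ generates an algebra $\mathfrak l'$ with $\dim\mathfrak l'>k$.

(c) There are $b_1,\dots,b_k\in B_L$ with $\|\operatorname{Ad}(b_1)\mathbf n\wedge\dots\wedge\operatorname{Ad}(b_k)\mathbf n\|\gtrsim1$.

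(d) Every $\boldsymbol\gamma$-stable set is $m_L$-stable.

*Proof.* (a) Along a subsequence each $\mathcal J_j$ is substantial or negligible. Let $k\ge3$ be maximal with $\mathcal J_k$ substantial. The zero set of $\mathcal J_{k+1}$ contains $0$. By Łojasiewicz's inequality, a negligible perturbation of the system lies in this zero set. It leaves $\mathcal J_k$ substantial.

(b) At some parameter, $k$ of the vectors $\partial_i\Phi\cdot\Phi^{-1}\in\mathfrak l$ have substantial wedge product. The map $\Phi$ is a restriction of the corresponding map for $(\boldsymbol\gamma,\gamma)$. So these vectors are negligibly close to $\mathfrak l'$, and $\dim\mathfrak l'\ge k$.

If equality held, the unit vector $p'$ of $\mathfrak l'$ would be negligibly close to $\pm p$. But the perturbed curve $\gamma'$ satisfies $\mathbf a\wedge\gamma'(\sigma)p'=\mathbf a\wedge p'=0$. This contradicts the hypothesis on $\gamma$.

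(c) $\Phi$ maps a small fixed cube at $0$ into $B_L$. Let $\mathcal I(\boldsymbol\gamma)$ be the integral of $\|\bigwedge_{i=1}^k\operatorname{Ad}(\Phi(\boldsymbol\sigma_i))\mathbf n\|^2$ over $k$ copies of this cube.

For any system, the span of $\operatorname{Ad}(L)\mathbf n$ is an ideal of $\mathfrak l$. It contains $\mathfrak h$, and hence contains $[\mathbf a,\mathfrak l]\supset\mathfrak l\cap\mathfrak g^+$. So it equals $\mathfrak l$. By Zariski density, $\mathcal I=0$ therefore implies $\mathcal J_k=0$. Łojasiewicz's inequality gives $\mathcal I\gg\mathcal J_k^C\gtrsim1$.

(d) By convolution, the set is $\Phi_*\mathrm{Leb}$-stable, say with precision $\rho_0$. Given a substantial $J$, take $s\in J$ and a substantial set $\Sigma$ of parameters with $\Phi(\Sigma)x_s\subset B(\rho_0)F(J)$.

Some $k\times k$ minor of $d\Phi\cdot\Phi^{-1}$ is a polynomial with substantial norm. By Remez's inequality we may shrink $\Sigma$ so that this minor is substantial on $\Sigma$. Choose a cube $\Delta$, of substantial but sufficiently small side, with $\Sigma\cap\Delta$ substantial. Fix $\boldsymbol\sigma_0\in\Sigma\cap\Delta$.

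The map $\boldsymbol\sigma\mapsto\Phi(\boldsymbol\sigma)\Phi(\boldsymbol\sigma_0)^{-1}$ sends $\Delta$ into $B_L$. By the inverse function theorem, it is injective with substantial Jacobian on each slice in the $k$ variables of the minor. By Fubini, the image of $\Sigma\cap\Delta$ has substantial $m_L$-measure. So (5.1) holds for $m_L$, with precision $O(\rho_0)$, at any $s'\in J$ with $\Phi(\boldsymbol\sigma_0)x_s\in B(\rho_0)x_{s'}$. ∎

**Lemma 6.2.** Let $f$ be a matrix coefficient of a fixed representation of $G$ of dimension $D$. Uniformly in $f$ and $L$,
$$m_L\{b:|f(b)|<\varepsilon\sup\nolimits_{B_L}|f|\}\ll\varepsilon^{1/D}.$$

*Proof.* Let $b_0$ maximize $|f|$ on the closure of $B_L$. For a unit vector $Y\in\mathfrak l$, the function $t\mapsto f(\exp(tY)b_0)$ solves a monic linear ODE of order $D$ with bounded constant coefficients. Its $(D-1)$-jet therefore has norm $\gg|f(b_0)|$ on $[0,1]$. The derivative of the jet is bounded by a constant times its norm.

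So on each of $O(1)$ subintervals, some derivative of order less than $D$ is $\gg|f(b_0)|$ in absolute value. The van der Corput sublevel estimate bounds the exceptional set of $t$ by $O(\varepsilon^{1/D})$. Integrate in polar coordinates about $b_0$. ∎

## 7. Proof of Theorem 2

By Lemma 5.3, $E$ is stable for the regular system $(\gamma_0,\gamma_1)$. Since $\dim\mathfrak l\le d$, iterating the following proposition gives the required contradiction.

**Proposition 7.1.** Suppose $E'$ is stable for a regular system with algebra $\mathfrak l$. Then, along a subsequence, some $E''\subset E'$ is stable for a regular system with algebra of larger dimension.

*Proof.* The complement $\mathfrak r=\mathfrak l^\perp$ is $H$-invariant. By Lemma 6.1(d), $E'$ is $m_L$-stable with some precision $\rho_0$.

**Step 0: parameters.** For $q\in\bigwedge^{\dim\mathfrak l}\mathfrak g$, consider the linear map
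$$\mathcal T_q(Y)=(Y\cdot q)\otimes q-q\otimes(Y\cdot q)\qquad(Y\in\mathfrak g).$$
Its kernel is the stabilizer of the line $\mathbb Rq$. Along a subsequence, each singular value of $\mathcal T_p$ is substantial or negligible. Apply Łojasiewicz's inequality to the minors. We obtain $\tilde p$, negligibly close to $p$, such that all nonzero singular values of $\mathcal T_{\tilde p}$ are substantial.

Put $\mathfrak m=\ker\mathcal T_{\tilde p}$, and enlarge $\rho_0$ so that $\|\tilde p-p\|\le\rho_0$. If $g$ is negligibly close to $1$, write $g=\exp(Y)\exp(Y')$ with $Y\perp\mathfrak m$ and $Y'\in\mathfrak m$. Expanding $\exp(Y)\tilde p$ to first order gives
$$\|Y\|\lesssim\angle(gp,p)+\rho_0.\tag{7.1}$$

Choose a huge $W$ growing so slowly that, for every $C$, we have $W^C\rho_0\to0$ and $(x,T)$ is eventually $W^C$-free. Let $\rho$ be adapted to $W$, and form $E^\natural\subset E^\flat\subset E'$. By stability there is a substantial $E^\sharp\subset E^\natural$ such that, for every $y\in F(E^\sharp)$,
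$$\Xi_y=\{b\in B_L:by\in B(\rho_0)F(E^\natural)\}\quad\text{is substantial.}$$

**Step 1: $H$ acts nontrivially on $\mathfrak r$.** Suppose it acts trivially, along a subsequence. This includes the case $\mathfrak r=0$. Fix $y\in F(E^\sharp)$ and put
$$Z=\{\exp(v)by:v\in\mathfrak r,\ \|v\|\le\rho,\ b\in\Xi_y\}.$$
The injectivity radius near $y$ is at least $\delta^{o(1)}$, so $\mu(Z)\gtrsim\rho^d$.

For a large constant $C$, take $0\le\phi\le1$ equal to $1$ on $B(C\rho)F$, vanishing off $B(2C\rho)F$, with $\|\phi\|_{\rm Lip}\ll1/\rho$. By (P1), $\mu(\phi)$ is negligible.

Put $\tau=W^{(d+2)/\kappa_0}$. Since $u_s$ commutes with $\exp\mathfrak r$, (5.2) shows that $\tau^{-1}\int_0^\tau\phi\circ u_s\,ds\gtrsim1$ on $Z$. Then (M) gives $\rho^d\lesssim\tau^{-2\kappa_0}\rho^{-2}\le\rho^{2d+2}$, which is impossible.

So $\mathfrak r$ contains a unit vector $Y$ of nonzero weight. Differentiating $\mathbf a\wedge p=0$ gives
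$$\|\mathbf a\wedge(Y\cdot p)\|=\|[Y,\mathbf a]\wedge p\|\gg1.$$
Hence $\|\mathcal T_p\|\gg1$, and $\mathfrak m$ is a proper subalgebra.

**Step 2: measuring divergence.** For $g\in B(O(\rho))$ and $b\in B_L$, write
$$bg=\exp(v_g(b))\,\psi_g(b),\qquad v_g(b)\in\mathfrak r,\quad\|v_g(b)\|\ll\rho.$$
Here $\psi_g:B_L\to L$ is $O(\rho)$-close to the inclusion in $C^1$. Define
$$D_\tau(g)=\sup\{\|\mathbf a\wedge u_sbgp\|:0\le s\le\tau,\ b\in B_L\}.$$

*Claim.* There is a constant $\varepsilon_0>0$ with the following property. If $\tau\ge W$ and $D_\tau(g)\le\varepsilon_0$, then all the vectors $w=\operatorname{Ad}(u_s)v_g(b)$, for $0\le s\le\tau$ and $b\in B_L$, satisfy
$$\|w\|\le1,\qquad\operatorname{dist}(w,\mathfrak g^+)\ll\rho.\tag{7.2}$$
Moreover,
$$\angle(gp,p)\lesssim1/\tau.\tag{7.3}$$

To prove this, note that $u_sbgp=\exp(w)p$ and $[\mathbf a,w]\in\mathfrak r$. So for small $w$,
$$\|\mathbf a\wedge u_sbgp\|\gg\|[\mathbf a,w]\|-O(\|w\|^2).$$
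Suppose $\|w\|$ first reaches a small constant $\varepsilon_1$ at time $s'\le\tau$. Then $s'\to\infty$, because $v_g(b)\to0$.

The vector $w$ is a polynomial in $s$ with derivative $[\mathbf n,w]$. So $\|[\mathbf n,w]\|\ll1/s'$ at time $s'$. The $H$-fixed component of $w$ is constant in $s$, hence $O(\rho)$. On the nontrivial summands of $\mathfrak g$, the maps $\operatorname{ad}\mathbf n$ and $\operatorname{ad}\mathbf a$ have no common kernel. Therefore $\|[\mathbf a,w]\|\gg\varepsilon_1$, which contradicts $D_\tau(g)\le\varepsilon_0$ when $\varepsilon_0$ is small.

Thus $\|w\|\le\varepsilon_1$ on $[0,\tau]$, and so $\|[\mathbf n,w]\|\ll1/\tau$ there. Since $\ker\operatorname{ad}\mathbf n\subset\mathfrak g^H\oplus\mathfrak g^+$, this proves (7.2).

At $s=0$ the same bound shows that $\mathbf n$ is within $O(1/\tau)$ of $\operatorname{Ad}(\exp v_g(b))\mathfrak l=\operatorname{Ad}(bg)\mathfrak l$. So every $\operatorname{Ad}(b^{-1})\mathbf n$, $b\in B_L$, is within $O(1/\tau)$ of $\operatorname{Ad}(g)\mathfrak l$. Lemma 6.1(c) now gives (7.3).

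**Step 3: a time at which orbits separate.** Some $\rho$-cell $\mathcal C$ is visited during $E^\sharp$ for time $\gtrsim\rho^dT$. Let $\nu$ be the law of $x_s$, for $s$ uniform among these times. For $y,y'\in\mathcal C$, let $g_{y'y}\in B(O(\rho))$ be the unique element with $y'=g_{y'y}y$. Put
$$\mathcal C_\tau(y)=\{y'\in\mathcal C:D_\tau(g_{y'y})\le\varepsilon_0\},\qquad\mathsf M(\tau)=\sup_{y\in\mathcal C}\nu(\mathcal C_\tau(y)).$$

Let $W^3\le\tau\le W^{O(1)}$. Since $D_\tau(g)\ll\tau^{O(1)}d(g,1)$, the pigeonhole principle gives $\mathsf M(\tau)\ge\tau^{-C_1}$ for a constant $C_1$.

For an upper bound, (7.3) and (7.1) show that any two points of $\mathcal C_\tau(y)$ differ by an element of $B(\tau^{-1/2})\exp(\mathfrak m_1)$. Apply (C) with $S=\tau^{1/4}$. With $c_0=1/(8A_0)$, we get
$$\mathsf M(\tau)\le W^{d+1}\tau^{-2c_0}.$$

Let $K=\delta^{-C_2}$, where the constant $C_2$ will be fixed in Step 4. Compare the two bounds along the progression $\tau=W^3K^i$. They force some $\tau\in[W^3,W^{O(1)}]$ to satisfy
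$$\mathsf M(K\tau)\le K^{-c_0}\mathsf M(\tau).$$
Indeed, otherwise $\mathsf M(\tau)\ge W^{-3C_1}\tau^{-c_0}$ along the progression, and this fails once $\tau^{c_0}>W^{3C_1+d+1}$.

Choose $y_*$ with $\nu(\mathcal C_\tau(y_*))\ge\mathsf M(\tau)/2$. Choosing greedily, we find at least $K^{c_0}/2$ points $y_i\in F(E^\sharp)\cap\mathcal C_\tau(y_*)$ with
$$D_{K\tau}(g_{y_jy_i})>\varepsilon_0\qquad(i<j).\tag{7.4}$$

**Step 4: two diverging orbits.** For each of these points $y$, write $\psi_y,v_y$ for $\psi_g,v_g$ with $g=g_{yy_*}$. For $b\in\Xi_y$, choose measurably $s_y(b)\in E^\natural$ with $by\in B(\rho_0)x_{s_y(b)}$. Put
$$\Theta_y=\{(\psi_y(b),\sigma):b\in\Xi_y,\ s_y(b)+\sigma\tau\in E^\flat\}\subset B_LB_L\times[0,1].$$

By (5.2), these sets have measure at least some substantial $\beta\le\delta$. This $\beta$ does not depend on $K$ or $\tau$, so we may fix $C_2$ with $K^{c_0}\ge\beta^{-2}$. By Cauchy–Schwarz, there are $y=y_i$ and $y'=y_j$, with $i<j$, such that $\Theta_y\cap\Theta_{y'}$ has measure $\gg\beta^2$.

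Put $g=g_{y'y}$. The expression defining $D_\tau$ is polynomial in $s$, so (7.4) gives $D_\tau(g)\gg K^{-O(1)}\gtrsim1$. By Lemma 6.2, there is $s_0\in[0,\tau]$ such that
$$\|\mathbf a\wedge u_{s_0}b'gp\|\gtrsim1\tag{7.5}$$
for all $b'\in B_L$ outside a set of measure $\beta^3$.

By Fubini, there are therefore $b\in\Xi_y$ and $b'\in\Xi_{y'}$ with three properties: $\psi_y(b)=\psi_{y'}(b')$; (7.5) holds; and the set
$$\Sigma=\{\sigma\in[0,1]:s_y(b)+\sigma\tau\in E^\flat,\ \ s_{y'}(b')+\sigma\tau\in E^\flat\}$$
is substantial.

Since $g=g_{y'y_*}g_{yy_*}^{-1}$, the first property gives $b'gb^{-1}=\exp(v_{y'}(b'))\exp(-v_y(b))$. Put
$$c(\sigma)=u_{\sigma\tau}b'gb^{-1}u_{-\sigma\tau}=\exp\big(\operatorname{Ad}(u_{\sigma\tau})v_{y'}(b')\big)\exp\big(-\operatorname{Ad}(u_{\sigma\tau})v_y(b)\big).$$

Both $y$ and $y'$ lie in $\mathcal C_\tau(y_*)$. So by (7.2), the two exponents are bounded polynomials on $[0,1]$, within $O(\rho)$ of $\mathfrak g^+$. They are $O(\rho)$ at $\sigma=0$. As $\mathfrak g^+$ is nilpotent, $c$ is within $O(\rho)$ of a curve $\gamma$ in the sense of §6.

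We have $c(\sigma)u_{\sigma\tau}by=u_{\sigma\tau}b'y'$, and $\rho_0\tau^{O(1)}\le\rho$. Hence
$$\gamma(\sigma)\,x_{s_y(b)+\sigma\tau}\in B(O(\rho))F\qquad(\sigma\in\Sigma).$$
Lemmas 5.2 and 5.1 give a substantial $E''\subset E'$ that is stable for the system enlarged by $\gamma$.

Finally, $c(\sigma)p=u_{\sigma\tau}b'gp$. So (7.5) gives $\sup_\sigma\|\mathbf a\wedge\gamma(\sigma)p\|\gtrsim1$. Lemma 6.1(a) and (b) complete the proof of the proposition, and of Theorem 2. ∎

## 8. Proof of Theorem 1

Now $H,\mathbf a,U$ are as in §1. For a subalgebra $\mathfrak m$, let $\Delta(\mathfrak m)$ be the maximum of $\operatorname{dist}(Y,\mathfrak m)$ over unit vectors $Y\in\mathfrak h$.

**Lemma 8.1.** If $\Delta(\mathfrak m)$ is sufficiently small, there is $g'\in G$ with $d(g',1)\ll\Delta(\mathfrak m)$ and $\mathfrak h\subset\operatorname{Ad}(g')\mathfrak m$.

*Proof.* By iteration, it suffices to halve $\Delta$ by a conjugation of size $O(\Delta)$. Suppose this cannot be done uniformly. Then there are $\mathfrak m_n\to\mathfrak m\supset\mathfrak h$, with $0<\Delta_n=\Delta(\mathfrak m_n)\to0$, for which no conjugation of size $n\Delta_n$ works.

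Let $P_n$ be the orthogonal projection to $\mathfrak m_n^\perp$. For $Y,Y'\in\mathfrak h$ we have $P_n[Y-P_nY,Y'-P_nY']=0$. Hence a subsequential limit of $P_n|_{\mathfrak h}/\Delta_n$ is a cocycle $\mathfrak h\to\mathfrak g/\mathfrak m$. By Whitehead's lemma it equals $Y\mapsto[Z,Y]\bmod\mathfrak m$ for some $Z$. Then $P_n\operatorname{Ad}(\exp(-\Delta_nZ))Y=o(\Delta_n)$ for unit $Y\in\mathfrak h$, a contradiction. ∎

If $U$ lies in a proper normal $\mathbb Q$-subgroup, then so does $H$, and (2) holds with $g=g_0$. Assume it does not, and put $t=\log T$.

In a representation of $H$, write $q=q_0+q_1$, with $q_0$ fixed by $H$ and $q_1$ in the invariant complement. By [Sh, §5],
$$\sup_{u\in\mathcal B}\|a_tuq\|\gg\|q_0\|+T^{c_1}\|q_1\|\tag{8.1}$$
for some $c_1>0$.

In particular, every nonzero integral wedge vector $v$ has $\sup_{\mathcal B}\|a_tug_0v\|\gg|g_0|^{-O(1)}$. Quantitative nondivergence [KM, Theorem 5.2] then gives $u_1\in\mathcal B$ for which $\operatorname{Ad}(a_tu_1g_0)\mathfrak g(\mathbb Z)$ has shortest vector $\gg|g_0|^{-O(1)}$. So $x_1=a_tu_1x_0$ satisfies $|x_1|\le(2|g_0|)^{O(1)}$.

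The algebra $\mathfrak h$ has finitely many nilpotent orbits. So we may fix a nonzero nilpotent $\mathbf n\in\mathfrak h$ and a compact $\Omega\subset H$ such that $\mathcal Z=\mathfrak u\cap\operatorname{Ad}(\Omega)\mathbf n$ has positive measure in $\mathfrak u$. Let $A,\kappa'$ be the constants of Theorem 2 for $\mathbf n$.

Apply the multidimensional form of (A) to $x_1$, with
$$\mathcal B'=\mathcal B\mathcal B^{-1},\qquad S=R^{1/(2A_0)},\qquad\eta=S^{-1/(4A)}.$$
Throughout, $A_1$ is taken sufficiently large.

**Case 1: there is an obstruction.** After conjugating $\mathbf M$ by an element of $\Gamma$, the vector $q=g_0v_M$ satisfies
$$\|a_tuq\|\le R^{1/2},\qquad\|\mathbf z\wedge a_tuq\|\le R^{1/2}T^{-1/A_0}$$
for all $u\in\mathcal B$ and all unit $\mathbf z\in\mathfrak u$. By (8.1), $\operatorname{ht}\mathbf M\le R$ and $\|q_1\|\ll RT^{-c_1}$.

Take $u=1$, and let $\mathbf z$ be an $\mathbf a$-eigenvector. The component of $\mathbf z\wedge a_tq$ with the same weight as $\mathbf z$ is $\mathbf z\wedge q_0+O(\|q_1\|)$. So $\|\mathbf z\wedge q_0\|\ll RT^{-c_2}$ for some $c_2>0$.

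The vector $q_0$ is $H$-fixed and $\operatorname{Ad}(H)\mathfrak u$ spans $\mathfrak h$. Hence $\|Y\wedge q\|\ll RT^{-c_2}$ for all unit $Y\in\mathfrak h$. Since $\|q\|\gg|g_0|^{-O(1)}$, we obtain
$$\Delta(\operatorname{Ad}(g_0)\operatorname{Lie}\mathbf M)\le T^{-c_2/2}.$$
Lemma 8.1 gives (2), with $g=g'g_0$.

**Case 2: there is no obstruction.** For $u\in\mathcal B$ outside a set of measure $O(\eta^{1/A_0})$, we can write $a_tux_0=g_u\Gamma$ with $|g_u|\le1/\eta$. For such $u$, at most $S^{C}$ groups $\mathbf M$ satisfy $\|g_uv_M\|\le S$. For each of them, the linear map $\mathbf z\mapsto\mathbf z\wedge g_uv_M$ on $\mathfrak u$ has norm at least $S^{-A_0}$.

Put $C'=C+A_0+1$. A union bound and Fubini give a single $\mathbf z=\operatorname{Ad}(h)\mathbf n\in\mathcal Z$, with $h\in\Omega$, such that
$$\|\mathbf z\wedge g_uv_M\|\ge S^{-C'}\quad\text{whenever }\|g_uv_M\|\le S,$$
outside a further set of $u$ of measure $O(1/S)$.

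Apply Theorem 2 to $h^{-1}g_u$, with parameter $S^{1/2}$ and time $T'=S^{A(C'+1)}$. The last display excludes its second alternative. Using the test function $\phi(h\,\cdot)$, we get
$$\frac1{T'}\int_0^{T'}\phi(\exp(s\mathbf z)a_tux_0)\,ds=\mu(\phi)+O(S^{-\kappa'/2}\|\phi\|_{\rm Lip}).$$

Now integrate over $u$. We have $\exp(s\mathbf z)a_t=a_tu'$, with $u'\in U$ of size $O(T'T^{-c_3})$ for some $c_3>0$. Left translation by $u'$ changes $\mathcal B$ by a set of measure $O(T'T^{-c_3})\le R^{-1}$. This proves (1) for a suitable $\kappa>0$.

**The maximal case.** If $\mathfrak h$ is maximal, (2) forces $\operatorname{Ad}(g)\operatorname{Lie}\mathbf M=\mathfrak h$. So $Hg\Gamma$ is periodic. Its volume is $\ll(|g_0|\operatorname{ht}\mathbf M)^{O(1)}$ by [EMV, §17] (see [Lin, Proposition 3.1]). Replacing $R$ by a small fixed power of itself gives the last assertion. ∎

## Appendix: proof of (M)

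Here $H$ is again the $\mathrm{SL}_2$ of §2. By smoothing, it suffices to prove polynomial decay of correlations along $u_s$ for smooth vectors in $L^2_0(X)$. Let $V$ be the unipotent radical of $G$.

The $V$-invariant functions live on a congruence quotient of $G/V$. In each $\mathbb Q$-simple factor, $\mathbf n$ projects nontrivially to a noncompact real simple factor. That real factor has a spectral gap on the mean-zero functions of the $\mathbb Q$-simple quotient, by property $(\tau)$ ([Cl]; see [GMO, §3]). This gives the decay for $V$-invariant functions, and settles the semisimple case.

Let $\mathcal L$ be their orthogonal complement. Let $V_1\le V$ be generated by the nontrivial $H$-summands of $\operatorname{Lie}V$.

*The space $\mathcal L$ has no $V_1$-fixed vectors.* By Green's criterion, $V_1$ is ergodic on the nilmanifold $Vg\Gamma$ unless $g\chi$ is $H$-fixed for some nonzero rational character $\chi$ of $\operatorname{Lie}V$. For a given $\chi$, this is an algebraic condition on $g$. If it held for all $g$, the kernel of the action on the span of $G\chi$ would be a normal $\mathbb Q$-subgroup containing $H$. Then $\chi$ would be $G$-fixed, contradicting perfectness. So $V_1$ is ergodic on almost every fibre.

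It remains to show that $\pi\otimes\bar\pi$ is $H$-tempered for every irreducible unitary representation $\pi$ of $H\ltimes V_1$ that is nontrivial on $V_1$. This gives a uniform polynomial decay rate, which passes to direct integrals.

We use the following fact. Let $V'$ be a representation of $H$ with no fixed vectors. Then a unitary representation of $H\ltimes V'$ with no $V'$-fixed vectors is $H$-tempered. Indeed, by Mackey's theory its restriction to $H$ is an integral of representations induced from stabilizers of nonzero characters. These stabilizers are proper algebraic subgroups of $H$, hence amenable.

Divide $V_1$ by the identity component of $V_1\cap\ker\pi$, and let $Z$ be its centre. If $H$ acts nontrivially on $Z$, apply the fact to $\pi$ with the normal subgroup $V'=[H,Z]$.

Otherwise $Z$ acts by a character, so $\dim Z=1$. Also $V_1\ne Z$, since $H$ acts nontrivially on $V_1$. Let $Z_2$ be the second centre. The commutator embeds $V'=Z_2/Z$ in the dual of $V_1/[V_1,V_1]$, which has no $H$-fixed vectors. By the Stone–von Neumann theorem, every noncentral one-parameter subgroup of $Z_2$ has Lebesgue spectrum in $\pi$. So $\pi\otimes\bar\pi$, which is trivial on $Z$, has no $V'$-fixed vectors, and the fact applies to it. ∎
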